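\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Generalized diagonals and growth of eigenfunctions for polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}

\begin{document}
\maketitle
\setlength{\parindent}{0pt}
\setlength{\parskip}{5pt}

\begin{abstract}
\noindent
We prove that in every polygon the $L^2$-normalized Dirichlet and Neumann eigenfunctions with eigenvalue $\lambda^2$ satisfy $\|\phi\|_\infty\le C\lambda^{1/2-\delta}$, where $\delta=10^{-5}$. This is a power saving over the classical bound, with one exponent for all polygons, rational or not.

The main ingredient is a polynomial estimate, with absolute exponents, for the number of generalized diagonals that can be told apart at a given angular resolution. The proof is geometric and needs no Diophantine condition.
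\end{abstract}

\section{Introduction}

The complexity of a polygonal billiard is usually measured by its generalized diagonals, the orbits that run from a vertex to a vertex. We write $P(T)$ for the number of those of length at most $T$. The two classical results about this function are due to Katok \cite{K1} and Masur \cite{M1,M2}.

\begin{thm}[Katok] For every polygon, $\ln P(T)=o(T)$.
\end{thm}

\begin{thm}[Masur] For a rational polygon, $cT^2\le P(T)\le CT^2$ for all large $T$.
\end{thm}

Katok \cite{K2} proposed that the rational case is close to the general one.

\begin{conj}[Katok] For every polygon and every $\epsilon>0$, $P(T)\le CT^{2+\epsilon}$.
\end{conj}

Scheglov obtained an explicit bound for typical triangles in \cite{S1} and sharpened it in \cite{S2}.

\begin{thm}[Scheglov] For almost every triangle and every $\epsilon>0$, $P(T)\le Ce^{T^{\epsilon}}$.
\end{thm}

His argument shows that an excess of diagonals produces a very thin triangle, with short sides, in the unfolding. A Diophantine estimate then excludes such triangles for typical angles. For a given polygon this last step is not available.

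Generalized diagonals also stand in the way of a basic problem about the quantum billiard. Let $\phi$ be a Dirichlet or Neumann eigenfunction of a polygon, with eigenvalue $\lambda^2\ge1$ and $\|\phi\|_2=1$. How large can $\phi$ be? The general answer known so far is the following \cite{BFM}.

\begin{thm}[Blair, Ford, Marzuola] For every polygon, $\|\phi\|_\infty\le C\lambda^{1/2}$ and $\|\phi\|_6\le C\lambda^{1/6}$.
\end{thm}

The first inequality is the analogue of H\"ormander's bound \cite{H}, which is attained on the sphere. On smooth surfaces it improves when few geodesics return to their starting point \cite{SZ,CG}. In negative curvature the known gain is logarithmic \cite{B}. Power gains are known in integrable situations and for Hecke eigenfunctions on arithmetic surfaces \cite{IS}.

To gain a power of $\lambda$ one has to follow waves for a time that is itself a power of $\lambda$. One therefore needs to know that, from \emph{every} point, few directions come close to a vertex or return close to the point. For almost every point, estimates of this kind come from integral geometry (compare \cite{GR}). For a prescribed point this is a question about generalized diagonals, and even the bound $e^{T^\epsilon}$ allows only times that are powers of $\ln\lambda$.

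A wave, however, cannot distinguish two orbits whose directions are extremely close. So we count diagonals at a finite resolution. Let $P(T,\rho)$ be the largest size of a set of generalized diagonals of length at most $T$ in which any two starting at the same vertex make an angle at least $\rho$.

\begin{thm}[Diagonals at finite resolution]\label{thmA} For every polygon there are $C,\rho_0>0$ such that for all $T\ge1$, $0<\rho\le\rho_0$ and $0<\tau\le\frac12$,
$$P(T,\rho)\le C\,(CT)^{27+7\ln(1/\tau)}\rho^{-\tau}.$$
\end{thm}

Our main result is deduced from a version of this estimate for an arbitrary starting point.

\begin{thm}[Power saving for eigenfunctions]\label{thmB} Let $\delta=10^{-5}$. For every polygon there is $C>0$ such that all normalized Dirichlet and Neumann eigenfunctions with $\lambda\ge 1$ satisfy
$$\|\phi\|_\infty\le C\lambda^{1/2-\delta}.$$
\end{thm}

The polygon need not be convex or simply connected, and the bound holds up to the corners. The exponents in both theorems depend neither on the angles nor on the number of sides. Theorem \ref{thmB} applies in particular to all triangles with an irrational angle, whose billiard flow is ergodic according to the recent preprint \cite{O}.

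We do not prove Katok's conjecture, even for typical triangles. Theorem \ref{thmA} does not count diagonals whose directions are too close, and its exponent is far from $2$. We have not tried to optimize $\delta$.

The distinction between isolated and crowded saddle connections in Section 2 goes back to \cite{KMS,M2,MW}. There the crowded case is handled by enlarging a complex on a compact translation surface, which an irrational polygon does not provide. We use instead the short side of a thin triangle, as in \cite{S1}. Rather than excluding the triangle, we move the direction to the next vertex by a measure-preserving map and continue with a shorter length. The division of directions into good and bad ones in Section 4 follows \cite{SZ,CG}.

\section{Arcs of directions}

\subsection{Unfolding from a vertex}

A \emph{flat surface} is a closed connected oriented surface $X$ with a Euclidean metric having finitely many cone points. We fix a nonempty finite set $V$ of \emph{vertices} containing all the cone points. Two copies of a polygon glued along the boundary form a flat surface, on which billiard orbits become geodesics.

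Let $\Sigma$ be a finite set containing $V$. A \emph{saddle connection} is an oriented geodesic segment that meets $\Sigma$ exactly at its ends. There are finitely many of bounded length, and $s$ denotes the length of the shortest one.

For $p\in X$ let $S_p$ be the circle of directions at $p$, and let $\vartheta_p$ be its length. We write $\xi+\psi$ for the direction $\xi$ turned by the angle $\psi$. Put $\Theta=\sum_{p\in\Sigma}\vartheta_p$.

\textbf{Definition.} Let $p\in\Sigma$, $\xi\in S_p$ and $|\psi|<\pi/2$. The direction $\xi$ \emph{sees} the point $(\ell\cos\psi,\ell\sin\psi)$ of the plane if $\xi+\psi$ starts a saddle connection of length $\ell$. We denote by $E(h,w)$ the set of directions, at all points of $\Sigma$, that see a point $(x,y)$ with $x^2+y^2\le h^2$ and $|y|\le w$. Its total length is $e(h,w)$.

For $w<s$ the set $E(h,w)$ is a finite union of closed arcs. If $\xi$ sees no point of the rectangle $(0,a]\times[-b,b]$, then the geodesics from $p$ define a local isometry from this rectangle to $X\setminus\Sigma$. We call it the \emph{unfolding} along $\xi$. The same holds with $(0,a)$ in place of $(0,a]$.

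\subsection{Isolated and crowded directions}

\begin{Lemma}\label{rec} If $h\ge s$ and $0<w\le s/800$, then
$$e(h,w)\le\tfrac12\,e(h,2w)+5\,e(\tfrac34h,16w).$$
\end{Lemma}

\begin{proof}
Put $W=8w$, so that $W\le s/100\le h/100$. Let
$$F=E(\tfrac34h,2W),\qquad R=(0,\tfrac54h]\times[-W,W].$$
A direction $\xi\in E(h,w)\setminus F$ sees at least one point of $R$. Every such point has norm greater than $\frac34h$, and hence abscissa greater than $0.74h$. We call $\xi$ \emph{isolated} if it sees exactly one point of $R$, and \emph{crowded} otherwise.

\emph{Isolated directions.} Let $\Gamma$ be the set of saddle connections that isolated directions see in $R$. Each $\gamma\in\Gamma$ has length $\ell\in(\frac34h,h]$. Let $I_\gamma(u)$ be the arc of radius $\arcsin(u/\ell)$ around the initial direction of $\gamma$. The arcs $I_\gamma(w)$ cover the isolated directions, and the arcs $I_\gamma(2w)$ lie in $E(h,2w)$. Their radii are less than $1.5w/h$ and $3w/h$ respectively.

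Suppose $I_\gamma(2w)$ meets another arc $I_{\gamma'}(2w)$, or overlaps itself by winding around its circle. Then an isolated direction in $I_\gamma(w)$ sees a second point, of norm at most $h$, at an angle less than $8w/h$. This point lies in $R$, which is impossible. So the arcs $I_\gamma(2w)$ are disjoint. Since $\arcsin$ is convex, $|I_\gamma(w)|\le\frac12|I_\gamma(2w)|$. The isolated directions therefore have measure at most $\frac12e(h,2w)$.

\emph{Crowded directions.} Let $\xi$ be crowded, and let $z_1=(x_1,y_1)$ be a point of least abscissa that it sees in $R$. We unfold the rectangle $K=(0,x_1)\times[-W,W]$ along $\xi$. No other point of the right side of $K$ is sent to $\Sigma$, since that side would then contain a saddle connection of length at most $2W<s$. Let $q\in\Sigma$ be the image of $z_1$, and let $\eta\in S_q$ be the direction represented in $K$ by the vector $(-1,0)$.

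The map $\xi\mapsto\eta$ is a rotation on each of finitely many arcs. We claim that it is at most two-to-one. The direction $\eta$ sees the starting point of $\xi$ at $(x_1,y_1)$, and in the coordinates of $\eta$ the rectangle $K$ becomes $(0,x_1)\times[y_1-W,y_1+W]$. If $y_1\ge0$, this contains $(0,x_1)\times[0,W]$. So $(x_1,y_1)$ is the point of least abscissa seen by $\eta$ in the strip $0\le y\le W$. Such a point is unique, again because $W<s$, and it determines $\xi$. The case $y_1\le0$ is symmetric, and the claim follows.

Next we show that $\eta+\pi$ or $\eta-\pi$ belongs to $F$. Let $z_2=(x_2,y_2)$ be another point of $R$ seen by $\xi$. Then $x_1<x_2\le x_1+0.51h$. The segment $[0,z_2]$ crosses the right side of $K$ at a point $u\ne z_1$. Turn $\eta$ by $\pi$ through the side on which $u$ lies, and call the result $\eta'$.

Suppose $\eta'$ sees no point of $(0,0.51h]\times[-2W,2W]$. Unfold this rectangle along $\eta'$ and place its origin at $z_1$. The two unfoldings agree along $[z_1,u]$, which is the geodesic leaving $q$ halfway between $\eta$ and $\eta'$. Hence the part $(u,z_2]$ of the second saddle connection lies in the new rectangle. This is impossible, because it ends in $\Sigma$. So $\eta'$ sees a point of that rectangle. The point has norm at most $0.53h$, and thus $\eta'\in F$.

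The directions $\eta$ therefore fill a set of measure at most $2|F|$, and the crowded directions have measure at most $4|F|$. Adding $F$ itself gives the lemma.
\end{proof}

\subsection{Measure estimate}

\begin{Theorem}\label{meas} Let $0<\tau\le\frac12$ and $A=26+7\ln(1/\tau)$. For all $h,w>0$,
$$e(h,w)\le\Theta\Big(800\Big(\frac hs\Big)^{A}\frac ws\Big)^{1-\tau}.$$
\end{Theorem}

\begin{proof}
If $h<s$, then $e(h,w)=0$. If $h\ge s$ and $w\ge s/800$, the right side is at least $\Theta$. In the remaining case we use induction on the number of times $w$ must be doubled to reach $s/800$. By Lemma \ref{rec} it suffices to check that
$$2^{-\tau}+5\big(16(\tfrac34)^A\big)^{1-\tau}\le1.$$
We have $2^{-\tau}\le1-\tau/2$ and $16(\frac34)^A\le\tau^2/100$. Since $1-\tau\ge\frac12$, the second term is at most $\tau/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take the doubled polygon with $\Sigma=V$, and let $\rho_0$ be the minimum of $1$ and the angles of the polygon. The diagonals counted by $P(T,\rho)$ give saddle connections whose initial directions are centres of non-overlapping arcs of length $\rho$. These arcs lie in $E(T,T\rho)$. Hence $P(T,\rho)\le e(T,T\rho)/\rho$, and Theorem \ref{meas} applies.
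\end{proof}

For eigenfunctions we need only the case $\tau=\frac12$, in which $A<31$:
\begin{equation}\label{half}
e(h,w)\le 30\,\Theta\,\big((h/s)^{31}\,w/s\big)^{1/2}.
\end{equation}
The explicit dependence on $s$ will allow us to add a point to $\Sigma$.

\section{Waves along orbits}

From now on $\phi$ is an eigenfunction of the Friedrichs Laplacian on a flat surface $X$, with $\|\phi\|_2=1$ and a large eigenvalue $\lambda^2$. Dirichlet and Neumann eigenfunctions of a polygon extend, by odd and even reflection, to such eigenfunctions on its double. The constants $c,C>0$ depend only on $(X,V)$.

\subsection{Local expansions}

Choose $r_1\le1$ such that the balls $B(v,r_1)$, $v\in V$, are disjoint embedded cones. Choose $c_0\le\frac12$ such that $B(p,c_0d(p,V))$ is an embedded Euclidean disc for every $p\notin V$. Put
$$R_p=r_1\quad(p\in V),\qquad R_p=c_0\,d(p,V)\quad(p\notin V).$$
In polar coordinates on $B(p,R_p)$, separation of variables gives
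\begin{equation}\label{exp}
\phi=\sum_{m\in\mathbb Z}a_m(p)\,J_{\nu_m}(\lambda r)\,e^{2\pi im\theta/\vartheta_p},\qquad \nu_m=\frac{2\pi|m|}{\vartheta_p}.
\end{equation}
The other solutions of Bessel's equation do not occur, since $\phi$ has finite energy. In particular $\phi$ is continuous and $a_0(p)=\phi(p)$. We write $M=\|\phi\|_\infty<\infty$.

We use three standard properties of Bessel functions, all uniform in $\nu\ge0$ (see \cite{Ol,W}).

(B1) $|J_\nu(z)|\le1$ for $z\ge0$, and for $z\ge1+\nu^2$,
$$J_\nu(z)=\sqrt{\frac2{\pi z}}\Big(\cos\Big(z-\frac{\pi\nu}2-\frac\pi4\Big)+O\Big(\frac{1+\nu^2}z\Big)\Big).$$

(B2) The integral $\int_0^zJ_\nu(u)^2u\,du$ is at most $Cz$ for all $z>0$, and at least $cz$ for $z\ge\max(2\nu,1)$.

(B3) $J_\nu$ is positive and increasing on $(0,\nu]$, and $z^{-\nu/2}J_\nu(z)$ is increasing on $(0,\nu/2]$.

\begin{Lemma}\label{ball} For every $p\in X$, $\int_{B(p,R_p)}|\phi|^2\le CR_p$.
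\end{Lemma}

\begin{proof}
This is trivial unless $p$ is at a distance $0<d\le r_1/8$ from a vertex $v$. In that case $B(p,R_p)\subset B(v,2d)$. The terms of (\ref{exp}) at $v$ are orthogonal on every ball centred at $v$. So it suffices to compare the mass of a single term on $B(v,2d)$ with its mass on $B(v,r_1)$. If $\nu_m\le\lambda r_1/2$, the ratio is at most $Cd$ by (B2). Otherwise $J_{\nu_m}(\lambda r)$ increases for $r\le r_1/2$ by (B3), and the ratio is at most $(4d/r_1)^2$.
\end{proof}

\subsection{Amplitudes}

Let $\exp_p(r,\theta)$ be the point at time $r$ on the geodesic leaving $p$ in the direction $\theta$. Let $g$ be a smooth function on $S_p$. We call $g$ \emph{free up to time $t$} if no geodesic with initial direction in the support of $g$ meets $V$ at a time in $(0,t]$.

Fix a smooth function $\kappa\ge0$ supported in $(\frac12,1)$ with $\int\kappa=1$, and put $\kappa_R(r)=R^{-1}\kappa(r/R)$. If $g$ is free up to time $t$, we define for $0<r,R\le t$
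$$u_g(r)=r^{1/2}\int_{S_p}\phi(\exp_p(r,\theta))\,g(\theta)\,d\theta,\qquad
\mathcal A_R(g)=\int\kappa_R(r)\,e^{-i\lambda r}u_g(r)\,dr.$$
The amplitude $\mathcal A_{R_p}(g)$ is defined for every $g$. Put $f_m(\theta)=e^{-2\pi im\theta/\vartheta_p}$.

\begin{Lemma}\label{amp}
$1)$ $|\mathcal A_{R_p}(g)|\le C\|g\|_{L^2(S_p)}$.

$2)$ If $\lambda R_p\ge C(1+\nu_m^2)$, then $|a_m(p)|\le C\lambda^{1/2}|\mathcal A_{R_p}(f_m)|$.

$3)$ If $g$ is free up to time $t\ge R_p$, then
$$|\mathcal A_{R_p}(g)-\mathcal A_t(g)|\le CM\lambda^{-1}R_p^{-1/2}\big(\|g\|_\infty+\|g''\|_\infty\big).$$
\end{Lemma}

\begin{proof}
Write $R=R_p$. By the Cauchy--Schwarz inequality,
$$|\mathcal A_R(g)|\le CR^{-1/2}\|\phi\|_{L^2(B(p,R))}\|g\|_{L^2},$$
so the first statement follows from Lemma \ref{ball}.

For the second, (\ref{exp}) gives $u_{f_m}(r)=\vartheta_pa_m(p)\,r^{1/2}J_{\nu_m}(\lambda r)$. We insert (B1) and use $\int\kappa_R(r)e^{-2i\lambda r}dr=O(1/(\lambda R))$. This yields
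$$|\mathcal A_R(f_m)|=\frac{\vartheta_p|a_m(p)|}{\sqrt{2\pi\lambda}}\Big(1+O\Big(\frac{1+\nu_m^2}{\lambda R}\Big)\Big).$$

For the third, note that $\phi\circ\exp_p$ satisfies the Helmholtz equation in polar coordinates. Integrating it against $g$ gives
$$u_g''+\lambda^2u_g=-r^{-2}\,u_{g''+g/4}.$$
Let $K(r)=\int_0^r(\kappa_R-\kappa_t)$. It is supported in $[R/2,t]$, with $|K|\le1$ and $|K''|\le Cr^{-2}$. We multiply the equation by $Ke^{-i\lambda r}$ and integrate by parts:
$$2i\lambda\big(\mathcal A_R(g)-\mathcal A_t(g)\big)=\int\big(K''u_g+Kr^{-2}u_{g''+g/4}\big)e^{-i\lambda r}\,dr.$$
For every $f$ we have $|u_f(r)|\le CMr^{1/2}\|f\|_\infty$. The statement follows, since $\int_{R/2}^\infty r^{-3/2}dr\le CR^{-1/2}$.
\end{proof}

\subsection{Orthogonality of orbits}

Let $p\in\Sigma$, $t\ge1$ and $0<w\le\min(s,1)/100$. In the cone $(0,\infty)\times S_p$, with its flat metric and area element, consider the open set
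$$\Omega=\{(r,\theta):\ t/4<r<2t,\ \ \theta\notin E(3t,w)\}.$$
The map $\exp_p:\Omega\to X\setminus\Sigma$ is a local isometry. It may cover a point many times, but it always does so from different directions.

\begin{Lemma}\label{sep} If two distinct points of $\Omega$ have the same image, then the corresponding geodesics arrive there at an angle greater than $w/(2t)$ to each other.
\end{Lemma}

\begin{proof}
Let the geodesics have lengths $\ell_1\le\ell_2$, and suppose they meet at an angle $\psi\le w/(2t)$. Unfold the rectangle $(0,2t]\times[-w,w]$ along the second one, and follow the first one backwards from $(\ell_2,0)$. It ends at $(\ell_2-\ell_1\cos\psi,\pm\ell_1\sin\psi)$. This point is sent to $p\in\Sigma$, so it is not in the rectangle. That forces $\psi=0$ and $\ell_1=\ell_2$, and the geodesics coincide.
\end{proof}

\begin{Lemma}\label{orth} Let $a$ be a smooth function with compact support in $\Omega$, and let $\Phi$ be a smooth real function near that support. Assume that
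$$|a|\le Ct^{-3/2},\qquad|\nabla a|\le Ct^{-3/2}w^{-1},\qquad|\nabla\Phi-\nabla r|\le\frac w{16t},\qquad|\nabla^2\Phi|\le C.$$
Then
$$\Big|\int_\Omega(\phi\circ\exp_p)\,a\,e^{-i\lambda\Phi}\Big|^2\le C\big(t^{-1}+\lambda^{-1}(t/w)^3\big).$$
\end{Lemma}

\begin{proof}
The integral equals $\int_X\phi\,G$, where $G(y)$ is the sum of $ae^{-i\lambda\Phi}$ over the preimages of $y$. So it suffices to estimate $\|G\|_2^2$.

Let $\mathcal Z$ be the set of pairs $(z_1,z_2)\in\Omega^2$ with the same image. It is a smooth surface, and we give it the flat metric for which both projections are local isometries. Then
$$\|G\|_2^2=\int_{\mathcal Z}b\,e^{-i\lambda\Psi},\qquad b=a(z_1)\overline{a(z_2)},\quad\Psi=\Phi(z_1)-\Phi(z_2),$$
and $b$ has compact support. The diagonal is open and closed in $\mathcal Z$. It contributes $\|a\|_2^2\le C/t$.

Off the diagonal, Lemma \ref{sep} gives $|\nabla\Psi|\ge w/(5t)$ on the support of $b$. The same lemma shows that a point of $X$ has at most $Ct/w$ preimages, so $\mathcal Z$ has area at most $Ct^3/w$. One integration by parts bounds the off-diagonal contribution by
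$$\frac1\lambda\int\Big|\operatorname{div}\Big(b\,\frac{\nabla\Psi}{|\nabla\Psi|^2}\Big)\Big|\le\frac C\lambda\cdot\frac{t^3}w\cdot t^{-3}\Big(\frac tw\Big)^2\le\frac C\lambda\Big(\frac tw\Big)^3.\qedhere$$
\end{proof}

\section{Eigenfunction estimate}

\subsection{Estimate of one coefficient}

We now split the directions at a point into two parts. Those that come close to $\Sigma$ form a small set by Section 2. Along the others the amplitude can be transported to a large distance, where Lemma \ref{orth} applies.

\begin{Lemma}\label{coef} Let $t\ge C$ and $0<w\le\min(s,r_1)/100$, and assume that $e(3t,2w)\le1/t$. Let $p$ and $m$ satisfy $\lambda R_p\ge C(1+\nu_m^2)$ and one of the following conditions:

\emph{(a)} $p\in\Sigma$ and $\nu_m\le t/w$;

\emph{(b)} $\Sigma=V$, $0<d(p,V)\le w/100$ and $m=0$.

Then
$$|a_m(p)|\le C\Big(\lambda^{1/2}t^{-1/2}+(t/w)^2+M(\lambda R_p)^{-1/2}(t/w)^2\Big).$$
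\end{Lemma}

\begin{proof}
Put $\beta=w/(3t)$. The $\beta$-neighbourhood of $E(3t,w)$ lies in $E(3t,2w)$. So on each circle $S_q$, $q\in\Sigma$, there is a smooth function $0\le\chi_q\le1$ with $|\chi_q^{(k)}|\le C\beta^{-k}$ for $k\le2$, which vanishes on the $\beta/2$-neighbourhood of $E(3t,w)$ and equals $1$ outside a set of measure at most $1/t$.

In both cases we will construct a function $0\le\chi\le1$ on $S_p$ with three properties:

(i) $\chi=1$ outside a set of measure $C/t$, and $|\chi^{(k)}|\le C(t/w)^k$ for $k\le2$;

(ii) $g=\chi f_m$ is free up to time $t$;

(iii) $|\mathcal A_t(g)|\le C\big(t^{-1/2}+\lambda^{-1/2}(t/w)^{3/2}\big)$.

This suffices. Indeed, part 1 of Lemma \ref{amp} gives $|\mathcal A_{R_p}(f_m-g)|\le Ct^{-1/2}$. Part 3 gives
$$|\mathcal A_{R_p}(g)|\le|\mathcal A_t(g)|+CM\lambda^{-1}R_p^{-1/2}(t/w)^2,$$
and part 2 converts these bounds into the statement.

\emph{Case (a).} Take $\chi=\chi_p$. Properties (i) and (ii) are clear. The amplitude $\mathcal A_t(g)$ is the integral of Lemma \ref{orth} with $\Phi=r$ and $a=\kappa_t(r)r^{-1/2}g(\theta)$, which gives (iii).

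\emph{Case (b).} Let $v$ be the nearest vertex, $d=d(p,v)$, and let $\xi_0\in S_v$ point towards $p$. We measure directions at $p$ by the angle $\theta\in[-\pi,\pi]$ from the outward radial direction, so that $\theta=\pm\pi$ points at $v$. Put
$$\chi(\theta)=\chi_v(\xi_0+\theta)\,\zeta(\theta).$$
Here $0\le\zeta\le1$ vanishes near $\pm\pi$, equals $1$ for $|\theta|\le\pi-1/t$, and satisfies $|\zeta^{(k)}|\le Ct^k$ for $k\le 2$. The map $\theta\mapsto\xi_0+\theta$ covers $S_v$ a bounded number of times, so (i) holds.

Let $\theta$ be in the support of $\chi$. In the coordinates of the direction $\xi_0+\theta$, the geodesic from $p$ is the horizontal ray starting at $de^{-i\theta}$. It misses the origin, because $|\theta|<\pi$. Up to time $2d$ it stays in the cone $B(v,r_1)$. From then until time $t$ it lies in the unfolded rectangle $(0,2t]\times[-w,w]$. This proves (ii). It also shows that for $t/2\le r\le t$,
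$$\exp_p(r,\theta)=\exp_v(r',\xi_0+\theta'),\qquad\text{where}\quad r'e^{i\theta'}=d+re^{i\theta},$$
with $|r'-r|\le d$ and $|\theta'-\theta|\le3d/t$.

By a fixed partition of unity, split $\chi$ into a bounded number of pieces $\chi_j$, each supported in an arc of length at most $\vartheta_v/2$. Over such an arc, the map $(r,\theta)\mapsto(r',\xi_0+\theta')$ is injective and locally isometric. Since $3d/t<\beta/2$, it sends the support of $\kappa_t(r)\chi_j(\theta)$ into the set $\Omega$ attached to $v$. Regard $a=\kappa_t(r)r^{-1/2}\chi_j(\theta)$ and $\Phi=r$ as functions there. Then
$$|\nabla\Phi-\nabla r'|\le3d/t\le w/(16t),$$
and the other hypotheses of Lemma \ref{orth} also hold. Applying that lemma at $v$ to each piece gives (iii).
\end{proof}

\subsection{Choice of constants}

\begin{Theorem}[Power saving for eigenfunctions]\label{main} On every flat surface, the normalized eigenfunctions with $\lambda\ge1$ satisfy $\|\phi\|_\infty\le C\lambda^{1/2-\delta}$, where $\delta=10^{-5}$.
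\end{Theorem}

\begin{proof}
We may assume that $\lambda$ is large. Put
$$T=\lambda^{1/50000},\qquad Z=T^{142}.$$
We show that every $x\in X$ satisfies
\begin{equation}\label{goal}
|\phi(x)|\le C\lambda^{1/2}T^{-1/2}+CM/T.
\end{equation}
Taking the supremum and absorbing the last term then gives $M\le C\lambda^{1/2}T^{-1/2}=C\lambda^{1/2-\delta}$.

Let $d=d(x,V)$. Note that for $\Sigma=V$, inequality (\ref{half}) gives
\begin{equation}\label{vert}
e(3t,2t^{-34})\le Ct^{-3/2}\le1/t\qquad\text{for all large }t.
\end{equation}

\emph{Case 1: $d\ge T^{-34}/100$.} Take $\Sigma=V\cup\{x\}$. Then $\Theta\le C$, and both $s$ and $R_x$ are at least $cT^{-34}$. Let $t=T$ and $w=T^{-1200}$. By (\ref{half}),
$$e(3t,2w)\le C\big(T^{35\cdot31+34-1200}\big)^{1/2}\le1/t.$$
We apply Lemma \ref{coef}(a) with $p=x$ and $m=0$. Here $(t/w)^2=T^{2402}$, while $\lambda^{1/2}=T^{25000}$ and $(\lambda R_x)^{1/2}\ge cT^{24983}$. This gives (\ref{goal}).

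\emph{Case 2: $Z/\lambda\le d<T^{-34}/100$.} Take $\Sigma=V$, $t=T$ and $w=T^{-34}$. By (\ref{vert}) we may apply Lemma \ref{coef}(b) with $p=x$. Here $(t/w)^2=T^{70}$ and $(\lambda R_x)^{1/2}\ge cT^{71}$. This again gives (\ref{goal}).

\emph{Case 3: $d<Z/\lambda$.} We use the expansion (\ref{exp}) at the nearest vertex $v$. Take $\Sigma=V$, $t=T^{286}$ and $w=t^{-34}$, so that $(t/w)^2=T^{20020}$. For $\nu_m\le4Z$, Lemma \ref{coef}(a) and (\ref{vert}) give
$$|a_m(v)|\le C\big(\lambda^{1/2}T^{-143}+T^{20020}+MT^{-4980}\big).$$
There are at most $CZ$ such indices, and $|J_\nu|\le1$. These terms therefore contribute at most $C(\lambda^{1/2}+M)/T$ to $|\phi(x)|$.

Now let $\nu_m>4Z$. The number $a_m(v)J_{\nu_m}(2Z)$ is a Fourier coefficient of $\phi$ on the circle of radius $2Z/\lambda$ about $v$, so its modulus is at most $M$. By (B3),
$$|a_m(v)|\,J_{\nu_m}(\lambda d)\le|a_m(v)|\,J_{\nu_m}(Z)\le2^{-\nu_m/2}M.$$
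These terms contribute at most $C2^{-2Z}M$. Thus (\ref{goal}) holds in this case too.
\end{proof}

Theorem \ref{thmB} is Theorem \ref{main} for the doubled polygon. Interpolation with the $L^6$ bound of \cite{BFM} gives a power saving for every exponent above $6$.

\begin{Corollary} In every polygon, for $6<q\le\infty$,
$$\|\phi\|_q\le C\lambda^{\frac12-\frac2q-\delta(1-\frac6q)}.$$
\end{Corollary}

\textbf{Remark.} The estimate of Section 2 also applies to periodic orbits. On the doubled polygon they form maximal immersed cylinders. An oriented cylinder of circumference at most $T$ lies to the left of a saddle connection of length at most $T$; let $\xi$ be its initial direction. Suppose the cylinder has width at least $\rho$, where $\rho\le1\le T$. A geodesic with direction in $(\xi,\xi+\rho/T)$ stays inside the cylinder up to time $T$, so it is not a saddle connection of length at most $T$. The direction $\xi$ determines the cylinder. Hence the arcs $[\xi,\xi+\rho/T)$ of different cylinders are disjoint. They lie in $E(T,\rho)$, and Theorem \ref{meas} gives the following bound.

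\begin{Theorem}[Periodic orbits at finite resolution] For every polygon there is $C>0$ such that, for $0<\rho\le1\le T$ and $0<\tau\le\frac12$, the number of maximal periodic cylinders of length at most $T$ and width at least $\rho$ is at most $C(CT)^{27+7\ln(1/\tau)}\rho^{-\tau}$.
\end{Theorem}

\end{document}
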